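\documentclass{article}
\usepackage{amssymb,amsmath}
\usepackage{amsthm}
\usepackage{hyperref}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}

\numberwithin{equation}{section}

\begin{document}

\title{\bf On representations of surface groups over finite fields and the $p$-adic integers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that for every $n$ there is a genus $g_0$ with the following property. If $g\geqslant g_0$ and $G$ is any subgroup of any $GL(n,\mathbb Z/p^k),$ then the mapping class group orbits of epimorphisms $\pi_1(\Sigma_g)\rightarrow G$ are classified by $H_2(G;\mathbb Z).$ This makes a theorem of Dunfield and Thurston uniform in the prime, and gives strong approximation for epimorphisms onto $SL(n,\mathbb F_p)$ in large genus at every prime $p\geqslant5.$ The same holds for all finite groups of bounded Pr\"ufer rank. We also obtain ergodicity for representations into compact $p$-adic linear groups. The main step is a finite version of Bowditch's question, which we answer by an algorithm resembling Yang's trace reduction.
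\end{abstract}


\section{Introduction}

Let $\Sigma_g$ be a closed oriented surface of genus $g\geqslant 2$ and let $G$ be a group. The mapping class group $Mod(\Sigma_g)$ acts on the conjugacy classes of homomorphisms $\rho:\pi_1(\Sigma_g)\rightarrow G$ and preserves their characteristic classes. Often these classes are, or are expected to be, the only invariants of the action. If $G$ is a compact connected Lie group, then the action is ergodic on each component of the character space, by Goldman\,\cite{G1} and Pickrell-Xia\,\cite{PX}. For $G=PSL(2,\mathbb R),$ Goldman\,\cite{G2} conjectured ergodicity for each non-extremal Euler class. March\'e-Wolff\,\cite{MW} tied this to Bowditch's question\,\cite{Bo} of whether a non-Fuchsian representation must send a simple closed curve to a non-hyperbolic element, and Yang\,\cite{Y} settled both problems for type-preserving representations of the four-punctured sphere group.

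This paper is about the case where $G$ is finite. Let $\mathcal M(\Sigma_g,G)$ be the set of conjugacy classes of epimorphisms $\rho:\pi_1(\Sigma_g)\rightarrow G.$ Its $Mod(\Sigma_g)$-orbits correspond to the connected components of the moduli space of connected unramified $G$-covers of curves of genus $g.$ The part of the Euler class is played by the \emph{Schur invariant} $\rho_*[\Sigma_g]\in H_2(G;\mathbb Z),$ which gives an invariant decomposition
$$\mathcal M(\Sigma_g,G)=\coprod_{c\in H_2(G;\mathbb Z)}\mathcal M_c(\Sigma_g,G).$$
Edmonds\,\cite{E} determined the orbits for abelian $G.$ Livingston\,\cite{Li} showed that two epimorphisms with the same Schur invariant become equivalent after enough trivial handles are added. Dunfield-Thurston\,\cite{DT} deduced that each $\mathcal M_c(\Sigma_g,G)$ is a single orbit once $g$ is large \emph{in terms of $G.$} Their argument uses the pigeonhole principle and needs $g>|G|.$ Putman\,\cite{Pu} later proved homological stability for the stabilizers, in a range which is linear in $|G|$ in general and depends only on the rank when $G$ is abelian.

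On a fixed surface these results reach only finitely many of the groups $SL(n,\mathbb F_p).$ The problem of treating all primes at once is the problem of strong approximation for character varieties, and most of the work on it concerns surfaces of the lowest complexity. For the once-punctured torus and $n=2,$ Bourgain-Gamburd-Sarnak\,\cite{BGS} and Chen\,\cite{C1} proved transitivity on the non-zero Markoff triples modulo every large prime. See \cite{C2} for other boundary traces, and \cite{KN} for the four-punctured sphere. For free groups, the analogous problem is Wiegold's conjecture (see \cite{Lu}). It was proved for $PSL(2,\mathbb F_p)$ by Gilman\,\cite{Gi}, and Avni-Garion\,\cite{AG} proved transitivity for simple groups of Lie type once the number of generators is large in terms of the Lie rank. To our knowledge, it has been open whether the theorem of Dunfield-Thurston holds from some genus on that does not depend on $p,$ even for $G=PSL(2,\mathbb F_p).$

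Our main result shows that it does. Recall that a finite group has \emph{Pr\"ufer rank} at most $n$ if each of its subgroups is generated by $n$ elements.

\begin{theorem}\label{main1} For every $n$ there is a constant $g_0(n)$ with the following property. Let $G$ be either
\begin{enumerate}[(1)]
\item a subgroup of $GL(n,\mathbb Z/p^k)$ for some prime power $p^k,$ or
\item a finite group of Pr\"ufer rank at most $n.$
\end{enumerate}
Then for all $g\geqslant g_0(n)$ and all $c\in H_2(G;\mathbb Z),$ the set $\mathcal M_c(\Sigma_g,G)$ is non-empty and is a single $Mod(\Sigma_g)$-orbit.
\end{theorem}

The bound has to depend on $n,$ since $(\mathbb Z/2)^n$ is not a quotient of $\pi_1(\Sigma_g)$ when $2g<n.$ The classification of finite simple groups is used only in case (2).

\begin{corollary}\label{strong} Let $n\geqslant2,$ let $g\geqslant g_0(n)$ and let $p\geqslant 5$ be a prime. Then $Mod(\Sigma_g)$ acts transitively on $\mathcal M(\Sigma_g,SL(n,\mathbb F_p)),$ and every epimorphism $\pi_1(\Sigma_g)\rightarrow SL(n,\mathbb F_p)$ is the reduction of a homomorphism $\pi_1(\Sigma_g)\rightarrow SL(n,\mathbb Z).$ For $g\geqslant g_0(2),$ the set $\mathcal M(\Sigma_g,PSL(2,\mathbb F_p))$ has exactly two orbits.
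\end{corollary}

As over $\mathbb R,$ the dynamics is controlled by the existence of simple closed curves with special images. Every element of a finite group is elliptic, and the useful version of Bowditch's question asks for a simple closed curve with trivial image. We find a whole handle.

\begin{theorem}\label{main2} For every $n$ there is a constant $h_0(n)$ with the following property. If $G$ is as in Theorem \ref{main1} and $g\geqslant h_0(n),$ then every homomorphism $\pi_1(\Sigma_g)\rightarrow G$ is trivial on some embedded one-holed torus. In particular, its kernel contains a non-separating simple closed curve.
\end{theorem}

Our method resembles that of Yang\,\cite{Y}, which has two parts. His Trace Reduction Algorithm moves from one system of simple closed curves to the next, changing a function of the traces monotonically, until a special curve has to appear. He then uses that the Dehn twist along an elliptic curve acts as a rotation and spreads a representation along a circle. We keep this view of Dehn twists, but not the lengths coordinates in which he works. Over a finite field every Dehn twist is a rotation, and its period is the order $e$ of the image of the curve. So our algorithm raises this order instead of lowering a trace. One step goes as follows. A single twist, together with a count of traces, produces many disjoint subsurfaces in each of which the simple loops take about $e^{\alpha}$ values or more, where $\alpha>0$ depends only on $n.$ Simple loops in disjoint subsurfaces can be multiplied. By the product theorem for simple groups of Lie type \cite{H,BGT,PS}, the products either fill the group or take $e^{\beta}$ values, with $\beta$ as large as we please. In the first case we find a trivial handle. In the second case, another count of traces gives a curve of order greater than $e.$

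Raising the order of a twist step by step is also the idea of the ``middle game'' of Bourgain-Gamburd-Sarnak\,\cite{BGS}. Their argument needs the starting order to be large in terms of $p.$ The extra handles allow us to start from any order. The use of trivial handles goes back to \cite{Li,DT}.

Since Theorem \ref{main1} is uniform in $k,$ it passes to the $p$-adic limit. Let $G$ be a closed subgroup of $GL(n,\mathbb Z_p)$ and let $G_k$ be its image modulo $p^k.$ A homomorphism $\pi_1(\Sigma_g)\rightarrow G$ has a Schur invariant in $\varprojlim H_2(G_k;\mathbb Z).$ We denote by $\mathcal M_c(\Sigma_g,G)$ the space of conjugacy classes of homomorphisms with dense image and invariant $c.$ The following is a non-archimedean counterpart of \cite{G1,PX}. For earlier work on $p$-adic orbit closures for $SL(2),$ see Salehi Golsefidy-Tamam\,\cite{ST}.

\begin{theorem}\label{main3} Let $G$ be a closed subgroup of $GL(n,\mathbb Z_p)$ and let $g\geqslant g_0(n).$ Then each $\mathcal M_c(\Sigma_g,G)$ is non-empty, and the $Mod(\Sigma_g)$-action on it is minimal and uniquely ergodic.
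\end{theorem}

We point out two things that are not proved here. Our constant $g_0(n)$ is very large, and we obtain nothing in small genus. Also, for groups over $\mathbb F_{p^f}$ our bound depends on $f,$ unlike that of \cite{AG} for free groups. The following weak analogue of Wiegold's conjecture therefore remains open.

\begin{conjecture} There is an absolute constant $g_0$ such that for every non-abelian finite simple group $G$ and every $g\geqslant g_0,$ each $\mathcal M_c(\Sigma_g,G)$ is a single orbit.
\end{conjecture}

Section \ref{Sec:2} fixes the notation and recalls Livingston's theorem. Section \ref{Sec:3} studies the set of values of the simple loops, and Section \ref{Sec:4} contains the trace counts and the twisting construction. Theorems \ref{main2}, \ref{main1} and \ref{main3} are proved in Sections \ref{Sec:5}, \ref{Sec:6} and \ref{Sec:7}, in this order.


\section{Words of handles}\label{Sec:2}

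We refer to \cite{FM} for the facts about mapping class groups used below. Let $\Sigma_{g,1}$ be the compact oriented surface of genus $g$ with one boundary component, with a base point on the boundary. Its fundamental group is free on standard generators $a_1,b_1,\dots,a_g,b_g,$ and the boundary is
$$\partial=[a_1,b_1]\cdots[a_g,b_g],\qquad\text{where }[a,b]=aba^{-1}b^{-1}.$$
The group $Mod(\Sigma_{g,1})$ is the group of automorphisms of $\pi_1(\Sigma_{g,1})$ that fix $\partial.$

Let $G$ be a finite group. We record a homomorphism $\sigma:\pi_1(\Sigma_{g,1})\rightarrow G$ as a \emph{word of genus $g$ in $G,$}
$$\sigma=(x_1,y_1)(x_2,y_2)\cdots(x_g,y_g),\qquad x_i=\sigma(a_i),\ y_i=\sigma(b_i),$$
and call the pairs $(x_i,y_i)$ its \emph{handles}. We write $\langle\sigma\rangle$ for the image of $\sigma$ and $T$ for the handle $(1,1).$ Concatenation of words corresponds to the boundary connected sum of surfaces. Two words are \emph{equivalent}, written $\sigma\sim\sigma',$ if they lie in the same $Mod(\Sigma_{g,1})$-orbit. Equivalence is compatible with concatenation.

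Each of the following moves comes from an automorphism fixing $\partial,$ as one checks by substitution:
\begin{equation}\label{one}
(x,y)\sim(xy,y),\qquad (x,y)\sim(x,yx),\qquad (x,y)\sim(y^{-1},yxy^{-1}),
\end{equation}
\begin{equation}\label{swap}
(x_1,y_1)(x_2,y_2)\sim(cx_2c^{-1},cy_2c^{-1})(x_1,y_1),\qquad c=[x_1,y_1],
\end{equation}
\begin{equation}\label{two}
(x_1,y_1)(x_2,y_2)\sim(x_1,uy_1)(ux_2u^{-1},y_2u^{-1}),\qquad u=y_1x_1^{-1}y_1^{-1}x_2.
\end{equation}
By (\ref{swap}), $T\sigma\sim\sigma T$ for every word $\sigma.$ For $g\geqslant2,$ the group $Mod(\Sigma_{g,1})$ is generated by the Humphries twists, each of which is supported on two consecutive handles.

A \emph{subsurface of genus $h$} is an embedded copy of $\Sigma_{h,1}.$ The restriction of $\sigma$ to a subsurface is a word, well defined up to equivalence and conjugation. We say that $\sigma$ \emph{has a trivial handle} if it is trivial on some subsurface of genus one. By the change of coordinates principle, this holds if and only if $\sigma\sim\sigma'T$ for some word $\sigma'.$

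We call $\sigma$ \emph{closed} if $\sigma(\partial)=1.$ The closed words are the homomorphisms $\pi_1(\Sigma_g)\rightarrow G.$ The group $Mod(\Sigma_{g,1})$ maps onto the group of orientation preserving automorphisms of $\pi_1(\Sigma_g),$ which contains the inner ones. Hence the equivalence classes of closed words of genus $g$ with image $G$ are the $Mod(\Sigma_g)$-orbits in $\mathcal M(\Sigma_g,G).$ Adding or deleting $T$ changes neither the image nor the Schur invariant. The following theorem is from \cite{Li}; see also \cite{DT}, Section 6.

\begin{theorem}[Livingston]\label{Liv} Every class in $H_2(G;\mathbb Z)$ is the Schur invariant of a closed word of some genus with image $G.$ If $\sigma$ and $\sigma'$ are closed words of the same genus with image $G$ and the same Schur invariant, then $\sigma T^m\sim\sigma'T^m$ for some $m\geqslant0.$
\end{theorem}


\section{Simple loops}\label{Sec:3}

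Let $I$ be a short interval in the boundary of $\Sigma_{g,1}$ that contains the base point. We orient $I$ so that $\partial$ is represented by the boundary arc that runs outside $I$ from the initial point of $I$ to its final point. A \emph{simple loop} is an element of $\pi_1(\Sigma_{g,1})$ represented by an embedded non-separating arc from a point of $I$ to a later point of $I.$ For example, $a_i$ and $b_i^{-1}$ are simple loops. By the change of coordinates principle, the simple loops form the $Mod(\Sigma_{g,1})$-orbit of $a_1.$ Their free homotopy classes are exactly the oriented non-separating simple closed curves.

For a word $\sigma,$ we define
$$A(\sigma)=\{\sigma(\alpha)\ |\ \alpha\text{ is a simple loop}\}\subset G.$$
Equivalently, $A(\sigma)$ is the set of first entries of the words equivalent to $\sigma.$ In particular it depends only on the equivalence class of $\sigma.$

\begin{lemma}\label{A} Let $\sigma$ and $\tau$ be words, and let $c=\sigma(\partial).$
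\begin{enumerate}[(1)]
\item $A(\sigma)$ generates $\langle\sigma\rangle.$
\item $A(\sigma\tau)$ contains $A(\sigma),$ $A(\tau)$ and the product set $A(\sigma)A(\tau).$
\item $A(\sigma)^{-1}=A(\sigma)c^{-1}=c^{-1}A(\sigma).$
\item If $\sigma$ sends a non-separating simple closed curve to an element of order $m,$ then $|A(\sigma)|\geqslant m.$
\end{enumerate}
\end{lemma}

\begin{proof} Part (1) holds because $A(\sigma)$ contains all $x_i$ and $y_i^{-1}.$

For (2), in the boundary connected sum the base interval of the first summand comes before that of the second. Let $\alpha$ and $\beta$ be simple loops of the two summands. Each of them is a simple loop of the sum. Joining the end of $\alpha$ to the start of $\beta$ along $I$ and pushing off the boundary gives an embedded arc that represents $\alpha\beta.$ It is non-separating because its homology class is non-zero.

For (3), let $\alpha$ be a simple loop. Take the parallel copy of $\alpha$ whose endpoints lie outside those of $\alpha.$ Run backwards along it, and then continue along the boundary, away from $\alpha,$ to the final point of $I.$ This is an embedded non-separating arc with its endpoints in the right order, so $\alpha^{-1}\partial$ is a simple loop. Hence $A(\sigma)^{-1}c\subset A(\sigma),$ and equality holds by counting. Conjugation by $\partial$ is a mapping class, so $cA(\sigma)c^{-1}=A(\sigma).$ This gives the second equality.

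For (4), after a change of coordinates the curve is $b_1.$ By (\ref{one}), $A(\sigma)$ then contains all $x_1y_1^j.$
\end{proof}

The next lemma is the usual handle slide. It turns a trivial curve into a trivial handle.

\begin{lemma}\label{slide} Let $x$ be central in $G,$ let $y\in G,$ let $\tau$ be a word of positive genus, and let $z$ be in the subgroup generated by $\langle\tau\rangle$ and $x.$ Then
$$(x,y)\tau\sim(x,zy)\tau'$$
for a word $\tau'$ that is congruent to $\tau$ modulo $\langle x\rangle.$ In particular, $(1,y)\tau$ has a trivial handle whenever $y\in\langle\tau\rangle.$
\end{lemma}

\begin{proof} Apply (\ref{two}) with $x_1=x,$ so that $u=x^{-1}x_2,$ and then apply the second move of (\ref{one}) to both handles. We get
$$(x,y)(x_2,y_2)\sim(x,x_2y)(x_2,y_2x).$$
Given $z\in A(\tau),$ apply a mapping class to $\tau$ that makes $z$ its first entry, do this move, and undo the mapping class. This proves the lemma for $z\in A(\tau).$ The set $A(\tau)$ does not change modulo $\langle x\rangle,$ and it generates the finite group $\langle\tau\rangle$ as a semigroup. By repeating, we can therefore multiply $y$ by any element of $\langle\tau\rangle,$ up to a power of $x.$ That power is corrected by the move $(x,y)\sim(x,yx).$
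\end{proof}

The product theorem concerns the cube of one set, whereas Lemma \ref{A} (2) gives products of different sets. A standard use of the Ruzsa triangle inequality passes from one to the other.

\begin{lemma}\label{cube} Let $\sigma_1,$ $\sigma_2$ and $\sigma_3$ be words of positive genus, and let $A_i=A(\sigma_i).$ Then
$$|A(\sigma_1\sigma_2\sigma_3)|^3\geqslant|A_1|\,|A_3|\,|A_2^3|,$$
where $A_2^3=A_2A_2A_2.$
\end{lemma}

\begin{proof} For subsets $X,$ $Y$ and $Z$ of $G$ we have
\begin{equation}\label{Ruzsa}
|Y|\,|XZ|\leqslant|XY^{-1}|\,|YZ|.
\end{equation}
Indeed, choose one factorization $w=xz$ of each $w\in XZ.$ Then $(y,w)\mapsto(xy^{-1},yz)$ is injective. Two applications of (\ref{Ruzsa}) give
$$|A_1|\,|A_2A_2A_3|\leqslant|A_2A_1^{-1}|\,|A_1A_2A_3|\quad\text{and}\quad|A_3|\,|A_2^3|\leqslant|A_2A_2A_3|\,|A_3^{-1}A_2|.$$
By Lemma \ref{A} (3) applied to $\sigma_2,$
$$|A_2A_1^{-1}|=|A_1A_2^{-1}|=|A_1A_2|\quad\text{and}\quad|A_3^{-1}A_2|=|A_2^{-1}A_3|=|A_2A_3|.$$
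Therefore $|A_1||A_3||A_2^3|\leqslant|A_1A_2||A_2A_3||A_1A_2A_3|.$ By Lemma \ref{A} (2), each of the three factors on the right is at most $|A(\sigma_1\sigma_2\sigma_3)|.$
\end{proof}


\section{Traces and Dehn twists}\label{Sec:4}

In this section $L$ is a finite simple group of Lie type in characteristic $p,$ of Lie rank at most $r.$ It acts faithfully on the Lie algebra of the corresponding adjoint algebraic group. Since $L$ is not a $p$-group, some composition factor of this module is non-trivial, and hence faithful. So we may regard $L$ as an irreducible subgroup of $GL(d,\overline{\mathbb F}_p),$ with $d$ bounded in terms of $r.$ We put
$$D=2d^3.$$
A subset of $L$ is \emph{spanning} if it spans the algebra of $d\times d$ matrices over $\overline{\mathbb F}_p.$ By Burnside's theorem, $L$ is spanning.

\begin{lemma}\label{trace} Let $Y\subset L$ be spanning and let $e\geqslant1.$ There are at most $e^D$ elements $x\in L$ such that $xy$ has order at most $e$ for all $y\in Y.$
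\end{lemma}

\begin{proof} Choose a basis $y_1,\dots,y_{d^2}$ of the matrix algebra in $Y.$ The trace form is non-degenerate, so $x$ is determined by the $d^2$ numbers $tr(xy_i).$ Each of these is a sum of $d$ roots of unity of order at most $e.$ There are at most $e^2$ such roots, so each number takes at most $e^{2d}$ values.
\end{proof}

For $F\geqslant1,$ we call a word in $L$ \emph{$F$-surjective} if its restriction to every subsurface of genus $F$ has image $L.$ This property is preserved by equivalence and by restriction to subsurfaces.

\begin{lemma}\label{span} If $\tau$ is an $F$-surjective word of genus at least $d^2F,$ then $A(\tau)$ is spanning.
\end{lemma}

\begin{proof} By Lemma \ref{A} (2), we may assume that $\tau=\tau_1\cdots\tau_{d^2}$ with each $\tau_j$ of genus $F.$ Let $V_0$ be the line of scalar matrices, and let $V_j$ be the linear span of
$$P_j=\big(A(\tau_1)\cup\{1\}\big)\cdots\big(A(\tau_j)\cup\{1\}\big).$$
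Then $V_{j-1}\subset V_j.$ If $V_{j-1}=V_j,$ then $V_{j-1}$ is invariant under right multiplication by $A(\tau_j),$ which generates $L.$ In that case $V_{j-1}$ contains $L$ and is the whole algebra. By counting dimensions, $P_{d^2-1}$ is spanning. For any $x\in A(\tau_{d^2}),$ the spanning set $P_{d^2-1}x$ lies in $A(\tau)$ by Lemma \ref{A} (2).
\end{proof}

We can now show that the rotation given by one Dehn twist supplies many disjoint subsurfaces at the same time. It is essential that the exponent $D$ below does not depend on their number $N.$

\begin{proposition}\label{twist} Let $\sigma$ be an $F$-surjective word of genus $N(1+d^2F)$ that sends a non-separating simple closed curve to an element of order $e.$ Let $m$ be the least integer such that $m\geqslant2$ and $e\leqslant Nm^D.$ Then
$$\sigma\sim\sigma_1\cdots\sigma_N,$$
where each $\sigma_i$ has genus $1+d^2F$ and $|A(\sigma_i)|\geqslant m.$
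\end{proposition}

\begin{proof} If $m=2,$ there is nothing to prove, because each $A(\sigma_i)$ generates the non-abelian group $L.$ So we assume that $m>2.$ Then $N(m-1)^D<e.$

Divide the standard handles into $N$ consecutive groups of $1+d^2F,$ and let $S_1,\dots,S_N$ be disjoint subsurfaces in the interior of the surface that carry these groups. Their complement is a connected planar surface. Write $S_i$ as the boundary connected sum of its first handle $H_i$ and a subsurface $S_i'$ of genus $d^2F.$ Let $\alpha_i$ be a simple loop of $H_i.$ There is an embedded arc in $H_i$ that crosses $\alpha_i$ exactly once and has both endpoints on the boundary of $S_i,$ away from the base interval. Join these $N$ arcs cyclically by disjoint arcs in the planar complement. The result is a simple closed curve $\delta$ that misses every $S_i'$ and crosses every $\alpha_i$ once. In particular, $\delta$ is non-separating. After replacing $\sigma$ by an equivalent word, we may assume that the image of $\delta$ has order $e.$

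Let $D_\delta$ be the Dehn twist along $\delta.$ Fix $i,$ and move the base point to that of $S_i.$ For each simple loop $\beta$ of $S_i',$ the product $\alpha_i\beta$ is a simple loop of $S_i.$ It crosses $\delta$ once, at a point of $\alpha_i.$ Hence
$$D_\delta^j(\alpha_i\beta)=\delta_i^{\,j}\alpha_i\beta\qquad\text{for all }j,$$
where $\delta_i$ is a loop freely homotopic to $\delta^{\pm1}$ that does not depend on $\beta$ or $j.$ So the restriction of $\sigma\circ D_\delta^j$ to $S_i$ takes on simple loops all the values
\begin{equation}\label{values}
u_i^jx_iy,\qquad y\in Y_i.
\end{equation}
Here $u_i=\sigma(\delta_i)$ has order $e,$ $x_i=\sigma(\alpha_i),$ and $Y_i$ is the set of values of $\sigma$ on the simple loops of $S_i'.$ By Lemma \ref{span}, $Y_i$ is spanning.

Call $j\in\mathbb Z/e$ \emph{bad for $i$} if all the elements (\ref{values}) have order at most $m-1.$ The $e$ elements $u_i^jx_i$ are distinct, so by Lemma \ref{trace} at most $(m-1)^D$ values of $j$ are bad for $i.$ Since $N(m-1)^D<e,$ some $j$ is bad for no $i.$ For this $j,$ each $S_i$ contains a non-separating simple closed curve whose image under $\sigma\circ D_\delta^j$ has order at least $m.$ We conclude by Lemma \ref{A} (4).
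\end{proof}


\section{Bowditch's question for finite groups}\label{Sec:5}

For a finite group $G,$ let $h(G)$ be the least $h\geqslant 1$ such that every word of genus $h$ in $G$ has a trivial handle. Then every word of larger genus has one too. We do not require the words to be closed or to have image $G.$ Theorem \ref{main2} is a consequence of the following

\begin{theorem}\label{main2'} For the groups $G$ in Theorem \ref{main1}, $h(G)$ is bounded by a constant $h_0(n)$ that depends only on $n.$
\end{theorem}

We first dispose of extensions and nilpotent groups, and then treat simple groups, which are the heart of the matter.

\subsection{Extensions and nilpotent groups}

\begin{lemma}\label{basic}
\begin{enumerate}[(1)]
\item $h(G)\leqslant|G|^2.$
\item If $K$ is a subgroup or a quotient of $G,$ then $h(K)\leqslant h(G).$
\item If $H$ is normal in $G,$ then $h(G)\leqslant h(H)\,h(G/H).$
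\item If $G$ is abelian and generated by $n$ elements, then $h(G)\leqslant2^n.$
\item If $G$ is nilpotent of Pr\"ufer rank at most $n,$ then $h(G)\leqslant 2^n.$
\end{enumerate}
\end{lemma}

\begin{proof} Part (1) is the pigeonhole argument of \cite{DT}. Let $m=|G|.$ In a word of genus $m,$ two of the products $x_1\cdots x_j$ with $0\leqslant j\leqslant m$ coincide. By Lemma \ref{A} (2), some simple loop then has trivial image. So a word of genus $m^2$ is equivalent to $(1,y_1)\tau_1\cdots(1,y_m)\tau_m$ for some elements $y_j$ and words $\tau_j.$ The $m+1$ subgroups $\langle y_{j+1},\dots,y_m\rangle,$ $0\leqslant j\leqslant m,$ are nested and cannot all be distinct. Hence $y_j\in\langle y_{j+1},\dots,y_m\rangle$ for some $j\geqslant1.$ Either $j=m$ and $y_m=1,$ or Lemma \ref{slide} applies.

Part (2) is clear for subgroups. It holds for quotients because every word lifts.

For (3), cut a word of genus $h(H)h(G/H)$ into $h(H)$ subwords of genus $h(G/H).$ Each subword is equivalent to one that has a handle with both entries in $H.$ By (\ref{swap}) and the normality of $H,$ these handles can be moved to the front while their entries stay in $H.$ There they form a word of genus $h(H)$ in $H.$

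For (4), by (3) it is enough to show that $h(G)\leqslant2$ for cyclic $G.$ A word of genus two in $G$ lifts to a homomorphism $H_1(\Sigma_{2,1};\mathbb Z)\rightarrow\mathbb Z.$ The mapping class group acts on homology through all of $Sp(4,\mathbb Z),$ which is transitive on primitive vectors. So the word is equivalent to $(x,1)T$ for some $x.$

For (5), we may assume that $n\geqslant1.$ Let $\sigma$ be a word of genus $2^n.$ Replacing $G$ by a subgroup, we may assume that $\langle\sigma\rangle=G.$ Let $H_0$ be the Frattini subgroup of $G$ and let $H_{i+1}=[H_i,G].$ Then $H_i=1$ for large $i.$ We show by induction that $\sigma\sim(x,y)\tau$ with $x,y\in H_i.$ For $i=0$ this follows from (4), as $G/H_0$ is abelian. Suppose it holds for $i,$ and pass to $G/H_{i+1}.$ There $x$ and $y$ are central and lie in the Frattini subgroup. Hence $\tau$ is surjective, and so is any word congruent to $\tau$ modulo $\langle x\rangle.$ By Lemma \ref{slide} and (\ref{one}),
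$$(x,y)\tau\sim(x,1)\tau'\sim(1,x)\tau'\sim(1,1)\tau'$$
as words in $G/H_{i+1}.$ Applying the same mapping classes to the word in $G$ gives the claim for $i+1.$
\end{proof}


\subsection{Simple groups of Lie type}

We need two results on product sets. The first is the product theorem, in the form given by Pyber-Szab\'o (\cite{PS}, Theorem 2). It was found by Helfgott\,\cite{H} for $SL(2,\mathbb F_p),$ and the general case is also due to Breuillard-Green-Tao\,\cite{BGT}.

\begin{theorem}[Product theorem]\label{product} For every $r$ there is $\epsilon>0$ such that the following holds. If $A$ generates a finite simple group $L$ of Lie type of Lie rank at most $r,$ then $|A^3|\geqslant\min\{|A|^{1+\epsilon},|L|\}.$
\end{theorem}

Gowers\,\cite{Go} showed that $XYZ=L$ whenever $|X||Y||Z|>|L|^3/\nu,$ where $\nu$ is the least dimension of a non-trivial complex representation of $L$ (see also \cite{NP}). By Landazuri-Seitz\,\cite{LS}, $\nu$ is at least a fixed power of $|L|$ when the Lie rank is bounded. Together these give the second result.

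\begin{theorem}[Gowers, Landazuri-Seitz]\label{Gowers} For every $r$ there is $\eta>0$ such that the following holds. If $X,$ $Y$ and $Z$ are subsets of a finite simple group $L$ of Lie type of Lie rank at most $r,$ and $|X||Y||Z|>|L|^{3-\eta},$ then $XYZ=L.$
\end{theorem}

\begin{proposition}\label{simple} For every $r$ there is a constant $C(r)\geqslant1$ with the following property. Let $L$ be a finite simple group of Lie type of Lie rank at most $r.$ If $h(K)\leqslant F$ for every proper subgroup $K$ of $L,$ then $h(L)\leqslant C(r)F.$
\end{proposition}

\begin{proof} Let $d$ and $D$ be as in Section \ref{Sec:4}, let $\epsilon$ and $\eta$ be as above, and let $\kappa=1+\epsilon/3.$ Choose $t\geqslant1$ such that $(2/3)^t<\eta/3.$ Then choose $s\geqslant1$ so large that the number $N=3^{s+t+1}+1$ satisfies
\begin{equation}\label{choice}
\kappa^s>D^2+D\log_2N.
\end{equation}
This is possible because the left side grows exponentially in $s$ and the right side linearly. All these constants are bounded in terms of $r.$

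We show that every word $\sigma$ in $L$ of genus $N(1+d^2F)$ has a trivial handle. If the restriction of $\sigma$ to some subsurface of genus $F$ has a proper image, then this holds by hypothesis. So we assume that $\sigma$ is $F$-surjective, and run the following
\medskip

{\it Order Increasing Algorithm:} Start with any non-separating simple closed curve. Suppose that the current curve has an image of order $e.$ Let $m$ and $\sigma\sim\sigma_1\cdots\sigma_N$ be given by Proposition \ref{twist}, and consider the set
\begin{equation}\label{test}
A(\sigma_1\cdots\sigma_{3^s})\,A(\sigma_{3^s+1})\subset A(\sigma).
\end{equation}
If all of its elements have order at most $e,$ then stop. Otherwise, one of them is the image of a simple loop and has order greater than $e.$ Take the corresponding simple closed curve as the next curve.
\medskip

The order grows at each step and is at most $|L|,$ so the algorithm stops. Lemma \ref{stop} below completes the proof.
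\end{proof}

\begin{lemma}\label{stop} When the Order Increasing Algorithm stops, $\sigma$ has a trivial handle.
\end{lemma}

\begin{proof} Let $e,$ $m$ and $\sigma_1,\dots,\sigma_N$ be the data of the last step. For $0\leqslant j\leqslant s+t+1,$ divide $\sigma_1,\dots,\sigma_{N-1}$ into consecutive groups of $3^j,$ and call the product of such a group a \emph{block of level $j$}. Let $\mu_j$ be the minimum of $|A(\tau)|$ over the blocks $\tau$ of level $j.$ Then $\mu_0\geqslant m\geqslant2,$ and $\mu_j$ is non-decreasing in $j$ by Lemma \ref{A} (2). A block of level $j+1$ is a product of three blocks of level $j.$ For each block $\tau$ the set $A(\tau)$ generates $L,$ since $\sigma$ is $F$-surjective. So Lemma \ref{cube} and Theorem \ref{product} give
\begin{equation}\label{recursion}
\mu_{j+1}^3\geqslant\mu_j^2\min\{\mu_j^{1+\epsilon},|L|\}.
\end{equation}

Step I: We show that $\mu_s^{1+\epsilon}>|L|.$ If not, then $\mu_j^{1+\epsilon}\leqslant|L|$ for all $j\leqslant s,$ and (\ref{recursion}) gives $\mu_{j+1}\geqslant\mu_j^\kappa$ for these $j.$ Using (\ref{choice}), $m\geqslant2$ and $e\leqslant Nm^D,$ we get
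$$\mu_s\geqslant m^{\kappa^s}>m^{D^2}N^D\geqslant e^D.$$
On the other hand, $A(\sigma_{3^s+1})$ is spanning by Lemma \ref{span}, and all elements of (\ref{test}) have order at most $e.$ By Lemma \ref{trace}, $\mu_s\leqslant|A(\sigma_1\cdots\sigma_{3^s})|\leqslant e^D.$ This is a contradiction.
\medskip

Step II: We show that $A(\sigma_1\cdots\sigma_{N-1})=L.$ By Step I, the minimum in (\ref{recursion}) equals $|L|$ for $j\geqslant s.$ Thus $|L|/\mu_{j+1}\leqslant(|L|/\mu_j)^{2/3}$ for these $j,$ and
$$|L|/\mu_{s+t}\leqslant|L|^{(2/3)^t}<|L|^{\eta/3}.$$
So $\mu_{s+t}^3>|L|^{3-\eta}.$ The word $\sigma_1\cdots\sigma_{N-1}$ is a product of three blocks of level $s+t,$ and the claim follows from Theorem \ref{Gowers} and Lemma \ref{A} (2).
\medskip

Step III: By Step II, $1\in A(\sigma_1\cdots\sigma_{N-1}).$ Hence $\sigma\sim(1,y)\tau\sigma_N$ for some $y\in L$ and some word $\tau.$ Since $\langle\sigma_N\rangle=L,$ Lemma \ref{slide} gives a trivial handle.
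\end{proof}


\subsection{A proof of Theorem \ref{main2'}}

We use the following structure theorem (\cite{LP}, Theorem 0.2).

\begin{theorem}[Larsen-Pink]\label{LarsenPink} For every $n$ there is a constant $J$ such that every finite subgroup $\Gamma$ of $GL(n)$ over a field of characteristic $p$ has normal subgroups $\Gamma_3\subset\Gamma_2\subset\Gamma_1$ with the following properties: $[\Gamma:\Gamma_1]\leqslant J,$ the group $\Gamma_1/\Gamma_2$ is a possibly empty direct product of finite simple groups of Lie type in characteristic $p,$ the group $\Gamma_2/\Gamma_3$ is abelian of order prime to $p,$ and $\Gamma_3$ is a $p$-group.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main2'}] By Lemma \ref{basic} (2), case (1) reduces to the full group $GL(n,\mathbb Z/p^k).$ We treat $GL(n,\mathbb F_p)$ first and deduce the rest from it.
\medskip

Step I: The group $GL(n,\mathbb F_p).$ Its Sylow $p$-subgroup has order $p^v,$ where $v=n(n-1)/2.$ Recall that a \emph{section} of a group is a quotient of a subgroup. Let $L_1,\dots,L_w$ be the simple groups of Lie type in characteristic $p$ that are sections of $GL(n,\mathbb F_p),$ listed up to isomorphism by non-decreasing order. None of these orders is divisible by $p^{v+1}.$ By the order formulas, this bounds both the Lie rank and the degree of the field over $\mathbb F_p.$ So $w$ is bounded in terms of $n,$ and so is the largest Lie rank $r$ of the $L_i.$

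Let $\Gamma$ be a subgroup of $GL(n,\mathbb F_p),$ and apply Theorem \ref{LarsenPink}. The group $\Gamma_1/\Gamma_2$ has at most $v$ simple factors, and $|\Gamma_3|\leqslant p^v.$ By the Schur-Zassenhaus theorem, $\Gamma_2/\Gamma_3$ is isomorphic to an abelian subgroup of $\Gamma$ of order prime to $p.$ Such a subgroup is diagonalizable over $\overline{\mathbb F}_p,$ hence generated by $n$ elements. It follows that every section $K$ of $GL(n,\mathbb F_p)$ has a subnormal series with one factor of order at most $J,$ at most $n+v$ cyclic factors, and at most $v$ factors from the list $L_1,\dots,L_w.$ If $B\geqslant1$ bounds $h$ on these last factors, then Lemma \ref{basic} gives
\begin{equation}\label{section}
h(K)\leqslant J^2\,2^{n+v}B^v.
\end{equation}
Define $B_0=1$ and $B_i=C(r)J^22^{n+v}B_{i-1}^v.$ We claim that $h(L_i)\leqslant B_i.$ A proper subgroup $K$ of $L_i$ is a section of $GL(n,\mathbb F_p),$ and the factors of Lie type in its series are among $L_1,\dots,L_{i-1}.$ By induction, (\ref{section}) holds for $K$ with $B=B_{i-1}.$ The claim now follows from Proposition \ref{simple}. Finally, (\ref{section}) with $B=B_w$ bounds $h(GL(n,\mathbb F_p))$ in terms of $n.$
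\medskip

Step II: The group $GL(n,\mathbb Z/p^k).$ The kernel of the reduction modulo $p$ is a $p$-group of Pr\"ufer rank at most $2n^2$ (\cite{DDMS}, Theorems 3.8 and 5.2). So the bound follows from Step I and Lemma \ref{basic} (3) and (5).
\medskip

Step III: Groups of Pr\"ufer rank at most $n.$ First let $R$ be such a group that is solvable. Its Fitting subgroup is nilpotent and is the intersection of the centralizers of the chief factors. Each chief factor is a vector space of dimension at most $n$ over a prime field. By Zassenhaus's theorem on solvable linear groups, the quotient of $R$ by its Fitting subgroup therefore has derived length bounded in terms of $n.$ (See \cite{R} for these facts.) By Lemma \ref{basic}, $h(R)$ is bounded in terms of $n.$

Now let $G$ be any group of Pr\"ufer rank at most $n,$ with solvable radical $R.$ The socle of $G/R$ is a product $S_1\times\dots\times S_m$ of non-abelian simple groups, and $G/R$ embeds in the automorphism group of this product. Each $S_i$ has even order, so $m\leqslant n.$ The outer automorphism group of each $S_i$ is solvable. Hence the quotient of $G/R$ by its socle has a solvable normal subgroup of index at most $n!.$ By Lemma \ref{basic} and the solvable case, it remains to bound $h(S_i).$ The elementary abelian subgroups of $S_i$ have rank at most $n.$ By the classification of finite simple groups, either $S_i$ has bounded order, or it is of Lie type with bounded Lie rank over a field of bounded degree over $\mathbb F_p.$ In the first case we apply Lemma \ref{basic} (1). In the second case $S_i$ embeds in $GL(n',\mathbb F_p)$ with $n'$ bounded in terms of $n,$ and we apply Step I.
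\end{proof}


\section{Orbits in $\mathcal M(\Sigma_g,G)$}\label{Sec:6}

Theorem \ref{Liv} gives no control on the number of handles that have to be added. We remove them again by a cancellation argument, which relies on the fact that $h(G)$ provides a trivial handle in \emph{every} subsurface of that genus.

\begin{proposition}\label{cancel} Let $G$ be a finite group, and let $\sigma$ and $\sigma'$ be words in $G$ of genus $g\geqslant5h(G).$ If $\sigma T\sim\sigma'T,$ then $\sigma\sim\sigma'.$
\end{proposition}

\begin{proof} Let $h=h(G),$ and let $\omega$ be a word of genus $g+1.$ A \emph{window} is a set of $h$ consecutive positions in $\omega.$ Given a window, write $\omega=\omega_1\tau\omega_2,$ where $\tau$ is the subword in the window. There is at least one word $\tau'$ with $\tau\sim\tau'T.$ For any such $\tau',$ we call the word $\omega_1\tau'\omega_2$ of genus $g$ a \emph{reduction} of $\omega$ at this window.
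\smallskip

Claim 1: All reductions of $\omega$ are equivalent. First consider reductions at two disjoint windows. Write $\omega=\omega_1\tau_1\omega_2\tau_2\omega_3$ with $\tau_i\sim\tau_i'T.$ Since $T$ can be moved past any word,
$$\omega_1\tau_1'\omega_2\tau_2\omega_3\sim\omega_1\tau_1'\omega_2\tau_2'T\omega_3\sim\omega_1\tau_1'T\omega_2\tau_2'\omega_3\sim\omega_1\tau_1\omega_2\tau_2'\omega_3.$$
In general, the complement of two windows has at least $3h$ positions and consists of at most three intervals. So it contains a third window, and both reductions are equivalent to a reduction at the third one.
\smallskip

Claim 2: Equivalent words have equivalent reductions. It is enough to consider two words that differ by a mapping class supported on two consecutive handles, since such mapping classes generate $Mod(\Sigma_{g+1,1}).$ Choose a window disjoint from these two handles. The two words agree in this window, and we reduce both there in the same way. The resulting words again differ by a mapping class supported on two consecutive handles. Now apply Claim 1.
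\smallskip

The words $\sigma$ and $\sigma'$ are reductions of $\sigma T$ and $\sigma'T$ at the last window. By Claim 2, they are equivalent.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}] Let $g_0(n)=5h_0(n)$ and let $g\geqslant g_0(n).$ By Theorem \ref{main2'}, $g\geqslant5h(G).$

Let $c\in H_2(G;\mathbb Z).$ By Theorem \ref{Liv}, there is a closed word with image $G$ and Schur invariant $c.$ If its genus is less than $g,$ we add copies of $T.$ If its genus is greater than $g,$ then it is equivalent to a word ending in $T.$ We delete this handle and repeat. So $\mathcal M_c(\Sigma_g,G)$ is non-empty.

Let $\sigma$ and $\sigma'$ represent two points of $\mathcal M_c(\Sigma_g,G).$ By Theorem \ref{Liv}, $\sigma T^m\sim\sigma'T^m$ for some $m.$ Applying Proposition \ref{cancel} $m$ times, we get $\sigma\sim\sigma'.$
\end{proof}

\begin{proof}[Proof of Corollary \ref{strong}] For primes $p\geqslant5,$ we have $H_2(SL(n,\mathbb F_p);\mathbb Z)=0$ and $H_2(PSL(2,\mathbb F_p);\mathbb Z)=\mathbb Z/2$ by Steinberg\,\cite{St}. This gives the numbers of orbits. Let $x$ and $y$ generate $SL(n,\mathbb F_p).$ The reduction $SL(n,\mathbb Z)\rightarrow SL(n,\mathbb F_p)$ is surjective, so the closed word $(x,1)(y,1)T^{g-2}$ lifts to a closed word in $SL(n,\mathbb Z).$ Having such a lift is preserved by equivalence, and all the epimorphisms are equivalent.
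\end{proof}


\section{Ergodicity of the $Mod(\Sigma_g)$-action}\label{Sec:7}

\begin{proof}[Proof of Theorem \ref{main3}] Write $c=(c_k)$ with $c_k\in H_2(G_k;\mathbb Z),$ and let $O_k=\mathcal M_{c_k}(\Sigma_g,G_k).$ A homomorphism to $G$ has dense image if and only if it maps onto every $G_k.$ By the compactness of $G,$ two homomorphisms that are conjugate in every $G_k$ are conjugate in $G,$ and every compatible sequence of conjugacy classes comes from a homomorphism to $G.$ Hence
$$\mathcal M_c(\Sigma_g,G)=\varprojlim O_k.$$

By Theorem \ref{main1}, each $O_k$ is a non-empty finite set on which $Mod(\Sigma_g)$ acts transitively. The maps $O_{k+1}\rightarrow O_k$ are equivariant. So they are surjective with fibers of constant size, and the inverse limit is non-empty. Every orbit in it projects onto every $O_k,$ and is therefore dense. The uniform probability measures on the sets $O_k$ are compatible and define an invariant probability measure on the limit. Any invariant Borel probability measure projects to the uniform measure on each $O_k,$ and so is equal to this one.
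\end{proof}


\end{document}
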